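```latex
\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ow}{\overline w}
\newcommand{\uw}{\underline w}
\newcommand{\ok}{\overline\kappa}
\newcommand{\uk}{\underline\kappa}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{\textbf{Isolated singularities of general conformally invariant fully nonlinear equations: asymptotics and expansions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

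\begin{abstract}
We consider positive solutions of
$$
f(\lambda(A^u))=1,\qquad \lambda(A^u)\in\Gamma\qquad\text{in } B_1\setminus\{0\}\subset\R^n,\quad n\ge3,
$$
where $\lambda(A^u)$ are the eigenvalues of the Schouten tensor of $u^{4/(n-2)}|dx|^2$ and $f$ is elliptic, symmetric and homogeneous. Neither concavity nor a variational structure is assumed. We prove that every solution equals $u_0(1+O(|x|))$ for some radial solution $u_0$ in $\R^n\setminus\{0\}$, and this rate is optimal. This extends to general $f$ the theorems of Caffarelli, Gidas and Spruck for the Yamabe equation and of Han, Li and Teixeira for the $\sigma_k$-Yamabe equation. A reflection argument takes the place of the Pohozaev identity. When $u_0$ is a Fowler solution, we expand $u$ to every order and construct solutions with prescribed asymptotics.

\medskip
\noindent{\it Keywords}: Isolated singularities, Schouten tensor, Fowler solutions, asymptotic expansions, moving planes

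\noindent{\it MSC (2020)}: 35J60; 35B40; 35C20; 53C18
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\ge3$. The subject of this paper is the behavior at the origin of positive solutions of
\begin{equation}\label{eq:main}
f(\lambda(A^u))=1,\qquad \lambda(A^u)\in\Gamma\qquad\text{in } B_1\setminus\{0\},
\end{equation}
where $\lambda(A^u)\in\R^n$ lists the eigenvalues of
$$
A^u=-\frac{2}{n-2}u^{-\frac{n+2}{n-2}}\nabla^2u+\frac{2}{(n-2)^2}u^{-\frac{2n}{n-2}}\big(n\,\nabla u\otimes\nabla u-|\nabla u|^2\,{\rm Id}\big).
$$
These are the eigenvalues of the Schouten tensor of $g=u^{4/(n-2)}|dx|^2$ with respect to $g$. By a theorem of A.~Li and Y.Y.~Li \cite{LL03}, every conformally invariant operator of second order is a symmetric function of them. The choice $f=\sigma_1$ gives the Yamabe equation. The choice $f=\sigma_k^{1/k}$, on the G\aa rding cone $\Gamma_k$, gives the $\sigma_k$-Yamabe equation of Viaclovsky \cite{V}.

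For the Yamabe equation, Caffarelli, Gidas and Spruck \cite{CGS} showed that an isolated singularity is either removable or modeled on a Fowler solution. This is a radial solution $u_0$ for which $|x|^{(n-2)/2}u_0$ is periodic in $\ln|x|$. Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS} found the next term, and Han, Li and Li \cite{HLL} found all further terms; see also \cite{HL,HHW}. Du and Yang \cite{DY} obtained such expansions for a variable scalar curvature and for the Caffarelli--Kohn--Nirenberg equation. More recent work treats non-flat background metrics \cite{HJ1,HJ2}, the boundary Yamabe equation \cite{JLX} and the polyharmonic equation \cite{Ko}. All of these equations are semilinear and variational.

For general $(f,\Gamma)$, Y.Y.~Li \cite{Li06} proved that $u\le C|x|^{-(n-2)/2}$ and that $u$ is close to its spherical averages. This leaves open whether $u$ approaches a radial \emph{solution}. Han, Li and Teixeira \cite{HLT} proved that it does for $f=\sigma_k^{1/k}$, with relative error $O(|x|^\alpha)$ for some $\alpha>0$. They used the classification of radial solutions by Chang, Han and Yang \cite{CHY}, and their result was refined in \cite{HLL}. The proofs rely on the special structure of $\sigma_k$, in particular on a conservation law of Pohozaev type. That law prevents the necks of $g$ from pinching more and more as $x\to0$. No such law is known for general $f$, and to our knowledge the general case has remained open. We settle it under the usual structural conditions, with concavity omitted.

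\medskip
\noindent{\bf Hypothesis H.} $\Gamma$ is an open convex symmetric cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$. The function $f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ is symmetric and homogeneous of degree one. Moreover, $f>0$ and $\partial_if>0$ in $\Gamma$ for all $i$, and $f=0$ on $\partial\Gamma$.
\medskip

After multiplying $u$ by a constant, we may and do assume $f(\frac12,\dots,\frac12)=1$. The \emph{bubbles} $\big(2r/(r^2+|x|^2)\big)^{(n-2)/2}$, $r>0$, are then solutions. Following Li and Nguyen \cite{LN}, define $\mu\in[0,n-1]$ by
$$
(-\mu,1,\dots,1)\in\partial\Gamma .
$$
For instance, $\mu=(n-k)/k$ if $\Gamma=\Gamma_k$.

\begin{theorem}\label{thm:main}
Assume Hypothesis H, and let $u\in C^2(B_1\setminus\{0\})$ be a positive solution of \eqref{eq:main}. Then the same equation has a smooth radial solution $u_0$ in $\R^n\setminus\{0\}$ such that
\begin{equation}\label{eq:asym}
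u(x)=u_0(|x|)\big(1+O(|x|)\big)\qquad\text{as } x\to0 .
\end{equation}
\begin{enumerate}[label=\rm(\roman*)]
\item If $\mu>1$, then $u_0$ is a Fowler solution or a bubble. In the second case the singularity is removable, in the sense that $u$ extends to a positive continuous viscosity solution in $B_1$.
\item If $\mu=1$, then $u(x)=|x|^{-\frac{n-2}{2}(1-\beta)+o(1)}$ for some $\beta\in(0,1]$.
\item If $\mu<1$, then $u(x)=u(0)+O(|x|^{1-\mu})$ for some $u(0)>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:complete}
The metric $u^{4/(n-2)}|dx|^2$ is complete at the origin if and only if $\mu>1$ and $u_0$ is a Fowler solution.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} applies to the quotients $(\sigma_k/\sigma_l)^{1/(k-l)}$ and to $\sigma_k^{1/k}$ of the Ricci tensor. The determinant of the Ricci tensor belongs to the case $\mu=1$. H\"older continuity as in {\rm(iii)} is already known; see \cite{GV,Li06,LN}. In the removable case of {\rm(i)} we do not claim smoothness at the origin.
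\end{remark}

To state the refined results, put $t=-\ln|x|$, $\theta=x/|x|$ and $w=t-\frac2{n-2}\ln u$. Then $g=e^{-2w}g_0$, where $g_0=dt^2+d\theta^2$ is the product metric on $\R\times\Sp^{n-1}$. Equation \eqref{eq:main} becomes
\begin{equation}\label{eq:w}
\cM(w):=f\big(\lambda(e^{2w}A[w])\big)-1=0,
\end{equation}
where eigenvalues are taken with respect to $g_0$ and
$$
A[w]=\nabla^2w+dw\otimes dw-\tfrac12|\nabla w|^2g_0+\tfrac12(d\theta^2-dt^2).
$$
Fowler solutions correspond to periodic, possibly constant, solutions $\xi(t)$ of \eqref{eq:w} with $|\xi'|<1$. We use the same name for $\xi$. Conformal invariance turns $\xi$ into the family of solutions
\begin{equation}\label{eq:xiy}
\xi_y(t,\theta)=\xi\big(t+\ln|\theta-e^{-t}y|\big)+\ln|\theta-e^{-t}y|
=\xi-e^{-t}(1+\xi')\,y\cdot\theta+O(e^{-2t}),\qquad y\in\R^n .
\end{equation}
This family shows that the error in \eqref{eq:asym} cannot be improved.

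Let $f_i$ denote $\partial_if$ at the eigenvalues of $e^{2\xi}A[\xi]$, with the eigenvalue in the $t$-direction listed first. The linearization of $\cM$ at $\xi$ is $e^{2\xi}f_1\cL$, where
\begin{equation}\label{eq:L}
\cL=\partial_t^2+d\,\partial_t+\omega\Delta_\theta+c,\qquad
\omega=\frac{f_2}{f_1},\quad d=\big(1-(n-1)\omega\big)\xi',\quad c=\frac{2e^{-2\xi}}{f_1}.
\end{equation}
On spherical harmonics of degree $l$ it acts as
$$
\cL_l=\partial_t^2+d\,\partial_t+c-\omega\lambda_l,\qquad\lambda_l=l(l+n-2).
$$
By Lemma \ref{lem:floquet}, for $l\ge1$ the kernel of $\cL_l$ contains a function $e^{-\rho_lt}p_l(t)$ with $p_l$ positive and periodic, and $1=\rho_1<\rho_2<\cdots\to\infty$. The \emph{index set} $\mathcal I[\xi]$ consists of all nonempty finite sums of the $\rho_l$, with repetitions allowed. In the next two theorems, each estimate $O(e^{-\gamma t})$ includes the derivatives of all orders.

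\begin{theorem}\label{thm:exp}
In Theorem \ref{thm:main}, suppose that $u_0$ is a Fowler solution, corresponding to $\xi$.
\begin{enumerate}[label=\rm(\roman*)]
\item There is $y\in\R^n$ such that $w=\xi_y+O(e^{-\gamma t})$ for every $\gamma<\min\{2,\rho_2\}$.
\item For every $\gamma>0$ there is an integer $J$ such that
$$
w(t,\theta)=\xi(t)+\sum_{\nu\in\mathcal I[\xi],\ \nu\le\gamma}\ \sum_{j=0}^{J}c_{\nu j}(t,\theta)\,t^je^{-\nu t}+O(e^{-\gamma t}).
$$
Each $c_{\nu j}$ is a finite sum of spherical harmonics whose coefficients are smooth and periodic in $t$, with the period of $\xi$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exist}
Assume Hypothesis H. Let $\xi$ be a Fowler solution, and let $\gamma>1$ differ from all $\rho_l$. Suppose that $\widehat w$ is smooth, $\widehat w-\xi=O(e^{-t})$ and $\cM(\widehat w)=O(e^{-\g't})$ with $\g'=\gamma$. Then, for $t_0$ large, \eqref{eq:w} has a smooth solution $w=\widehat w+O(e^{-\gamma t})$ in $(t_0,\infty)\times\Sp^{n-1}$.
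\end{theorem}

One may take $\widehat w=\xi+e^{-\rho_lt}p_lY$, where $Y$ is any spherical harmonic of degree $l\ge1$ and $\rho_l<\gamma<2\rho_l$. Hence every exponent $\rho_l$ does occur.

The scheme for Theorems \ref{thm:exp} and \ref{thm:exist} is that of Du and Yang \cite{DY}, which builds on \cite{KMPS,HLL,HL}. One conjugates each $\cL_l$ by a positive function so that it obeys the maximum principle, and reads off the Floquet exponents. The expansion then follows by iteration, and existence follows by a contraction. For \eqref{eq:main} we conjugate by the kernel element of the preceding degree, so nothing explicit about $f$ is needed.

The main difficulty is to reach the stage where one can linearize, that is, to prove Theorem \ref{thm:main}. Two arguments are used for this. First, we reflect $w$ in a continuous family of slabs whose two faces move separately. This shows that a neck cannot be thinner than the thinnest earlier neck, up to a summable error. Moving planes go back to \cite{GNN}, and they were used on singular solutions in \cite{CGS,CL97,Li06}; here they replace the conservation law. Second, when $w\to\infty$ the ellipticity may degenerate. In that case we fit an exact radial solution between $\min_\theta w$ and $\max_\theta w$, in the way one fits an affine function between a concave and a convex one.

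Section \ref{sec:pre} collects facts about radial solutions and about limits of $w$. Section \ref{sec:asym} proves Theorem \ref{thm:main} and Corollary \ref{cor:complete}. Section \ref{sec:fowler} proves Theorems \ref{thm:exp} and \ref{thm:exist}, using the linear theory in Appendix \ref{app}.

\section{Preliminaries}\label{sec:pre}

From now on Hypothesis H is in force. After a dilation we may assume that $u$ solves the equation in $B_2\setminus\{0\}$. Set
$$
\ow(t)=\max_\theta w(t,\theta),\qquad \uw(t)=\min_\theta w(t,\theta),\qquad t\ge0 .
$$
Besides standard elliptic theory we use two known results. The first is due to Li \cite[Theorems 1.1 and 1.3]{Li06}.

\begin{lemma}\label{lem:Li}
There is $C$ such that $|x|^{(n-2)/2}u(x)\le C$ and $|u(x)/u(x')-1|\le C|x|$ whenever $0<|x|=|x'|\le1$. Equivalently,
\begin{equation}\label{eq:osc}
\uw\ge-C\qquad\text{and}\qquad 0\le\ow-\uw\le Ce^{-t}\qquad\text{for } t\ge0 .
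\end{equation}
\end{lemma}

The second is a special case of Savin's small perturbation theorem \cite[Theorem 1.1]{Sa}.

\begin{lemma}\label{lem:savin}
Let $\mathcal F(M,p,z,x)$ be smooth for all symmetric matrices $M$, all $p\in\R^n$, $z\in\R$ and $x\in\overline B_1$. Suppose $D_M\mathcal F>0$ and $\mathcal F(0,0,0,x)=0$. For each $\delta>0$ there is $\varepsilon>0$ with the following property. Every $C^2$ solution of $\mathcal F(\nabla^2\varphi,\nabla\varphi,\varphi,x)=0$ in $B_1$ with $|\varphi|\le\varepsilon$ satisfies $\|\varphi\|_{C^{2,1/2}(B_{1/2})}\le\delta$.
\end{lemma}

It is convenient to have an operator defined on all symmetric matrices. The function $r\mapsto f(\lambda(M-r\,{\rm Id}))$ decreases strictly from $\infty$ to $0$ on the half-line where it is defined. Let $F(M)$ be the value of $r$ at which it equals $1$. By the implicit function theorem, $F$ is a smooth symmetric function of the eigenvalues with positive partial derivatives. Hence $F$ is smooth in $M$, and $DF>0$. Equations \eqref{eq:main} and \eqref{eq:w} read
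$$
F(A^u)=0\qquad\text{and}\qquad F(e^{2w}A[w])=0 .
$$
Viscosity solutions are understood with respect to $F$. By strict ellipticity, $C^2$ solutions are smooth. The difference of two solutions satisfies a linear equation that is locally uniformly elliptic.

\medskip
\noindent{\bf The radial equation.} Write
$$
\kappa(y,p)=\tfrac12e^{2y}(1-p^2),\qquad \kappa[\eta]=\kappa(\eta,\eta').
$$
For $\eta=\eta(t)$, the eigenvalues of $e^{2\eta}A[\eta]$ are $(e^{2\eta}\eta''-\kappa[\eta],\kappa[\eta],\dots,\kappa[\eta])$, and
\begin{equation}\label{eq:kprime}
\kappa[\eta]'=\eta'\big(2\kappa[\eta]-e^{2\eta}\eta''\big).
\end{equation}
Define
$$
\phi(\kappa)=\inf\{s: F({\rm diag}(s,\kappa,\dots,\kappa))\ge0\}\in(-\infty,\infty].
$$
Then $\phi$ is nonincreasing and $\phi(\frac12)=\frac12$. Also $\phi(\kappa)\ge-(n-1)\kappa$, because $\Gamma\subset\Gamma_1$. In a neighborhood of $[\frac12,\infty)$ the function $\phi$ is finite and smooth, and $f(\phi(\kappa)/\kappa,1,\dots,1)=1/\kappa$. Therefore
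\begin{equation}\label{eq:phi}
\big(\phi(\kappa)/\kappa\big)'<0\quad\text{for }\kappa\ge\tfrac12,\qquad\lim_{\kappa\to\infty}\phi(\kappa)/\kappa=-\mu .
\end{equation}
The radial form of \eqref{eq:w} is
\begin{equation}\label{eq:ode}
\xi''=G(\xi,\xi'),\qquad G(y,p):=e^{-2y}\big(\phi(\kappa)+\kappa\big),\quad\kappa=\kappa(y,p).
\end{equation}
The properties of $\phi$ give
\begin{equation}\label{eq:G}
G\ge-n\ \text{ everywhere},\qquad G\le1\ \text{ if }\kappa\ge\tfrac12,\qquad G\ge e^{-2y}\big(\tfrac12+\kappa\big)\ \text{ if }\kappa\le\tfrac12 .
\end{equation}
If $\mu\le1$, then \eqref{eq:phi} and \eqref{eq:G} show that $G$ has a positive lower bound on each compact subset of $\{|p|\le1\}$.

For $\kappa>\frac12$ let
$$
\Theta(\kappa)=\int_1^\kappa\frac{ds}{s-\phi(s)},\qquad I(y,p)=\Theta(\kappa(y,p))-y .
$$
Since $0<s-\phi(s)\le C(s-\frac12)$, the map $\Theta$ is an increasing diffeomorphism from $(\frac12,\infty)$ onto $\R$. Let $\Psi$ be its inverse. We set $\Theta(\kappa)=-\infty$ for $\kappa\le\frac12$, and $\Psi(-\infty)=\frac12$.

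A \emph{profile} is a maximal solution of \eqref{eq:ode} with $\kappa[\xi]\ge\frac12$ at some point. For $\sigma_k$, the next lemma is contained in \cite{CHY}.

\begin{lemma}\label{lem:profile}
Every profile is defined on $\R$ and satisfies $|\xi'|<1$. Either $\xi=\ln\cosh(t-t_0)$, which corresponds to a bubble, or $\kappa[\xi]>\frac12$ and $I(\xi,\xi')$ is constant.
\begin{enumerate}[label=\rm(\roman*)]
\item Let $\mu>1$. There is exactly one constant profile $\xi_*$. The point $(\xi_*,0)$ is the only critical point of $I$, and it is a nondegenerate maximum. Every other nonempty level set of $I$ is a single periodic orbit. Each profile is even about some point and satisfies $\min\xi\le\xi_*$.
\item Let $\mu\le1$. Then $\xi'(t)\to\beta\in(0,1]$ as $t\to\infty$. If $\mu<1$, then $\xi(t)=t+{\rm const}+O(e^{-(1-\mu)t})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:kprime}, $\kappa=\kappa[\xi]$ satisfies $\kappa'=\xi'(\kappa-\phi(\kappa))$. So either $\kappa\equiv\frac12$, which gives $\xi=\ln\cosh(t-t_0)$, or $\kappa>\frac12$ and $I$ is constant. In both cases $\xi'^2\le1-e^{-2\xi}$, so $\xi$ is global. In the second case
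$$
\xi'^2+e^{2I}q(\xi+I)=1,\qquad q(y):=2e^{-2y}\Psi(y),\qquad(\ln q)'=-1-\phi(\Psi)/\Psi .
$$
By \eqref{eq:phi}, the function $(\ln q)'$ has positive derivative and increases from $-2$ to $\mu-1$.

If $\mu>1$, then $q$ has a single critical point, which is a nondegenerate minimum, and $q\to\infty$ at both ends. This describes the level sets of $I$. The statement on critical points follows from
$$
I_p=-\Theta'e^{2y}p,\qquad I_y=\frac{\kappa+\phi(\kappa)}{\kappa-\phi(\kappa)}
$$
and \eqref{eq:phi}. At a minimum point of $\xi$ we have $G(\xi,0)\ge0$, which means $\xi\le\xi_*$. Evenness about that point follows from uniqueness for \eqref{eq:ode}.

If $\mu\le1$, then $\xi$ is convex and nonnegative. It cannot stay bounded as $t\to\infty$, since otherwise $\xi''$ would have a positive lower bound. So $\xi'\to\beta>0$. If $\mu<1$, then $(\ln q)'\le\mu-1$ gives $1-\xi'^2\le Ce^{-(1-\mu)\xi}$, and this also holds for bubbles. Hence $\xi=t+O(1)$, and one more integration gives the claim.
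\end{proof}

\noindent{\bf The extremal functions.} The function $\ow$ is locally semiconvex, and $\uw$ is locally semiconcave. Primes will denote right derivatives. Thus $\ow'$ is locally the sum of a nondecreasing function and a Lipschitz function. The same is true of $H(\ow,\ow')$ whenever $H$ is $C^1$ and nondecreasing in its second variable. Such a function jumps only upward, and its increment is at least the integral of its a.e.\ derivative. For $\uw$ the directions are reversed. We will integrate a.e.\ differential inequalities in this sense without further comment.

\begin{lemma}\label{lem:extremal}
For a.e.\ $t\ge0$,
\begin{equation}\label{eq:subsuper}
\ow''\ge G(\ow,\ow')\qquad\text{and}\qquad\uw''\le G(\uw,\uw').
\end{equation}
Moreover, $-1-Ce^{-t}\le\ow'\le1$ for $t\ge0$.
\end{lemma}

\begin{proof}
Suppose $\ow$ is twice differentiable at $t$, and let $w(t,\theta)=\ow(t)$. At $(t,\theta)$ we have $\nabla w=\ow'\partial_t$ and $\nabla^2w\le\ow''dt^2$. Hence $F(e^{2\ow}A[\ow])\ge0$, which is the first inequality. The second is proved in the same way.

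Since $\Gamma\subset\Gamma_1$, the function $u$ is superharmonic. So $m=\min_{|x|=r}u$ is a positive concave function of $s=r^{2-n}\in(2^{2-n},\infty)$. This gives $0\le m_s/m\le(s-2^{2-n})^{-1}$. Finally, $\ow'=1-2sm_s/m$.
\end{proof}

\begin{lemma}\label{lem:modica}
Let $\eta$ be locally semiconvex on $[t_1,\infty)$, with $\eta'\le1$ and $\eta''\ge G(\eta,\eta')$ a.e. If $\eta'(t_1)\ge0$, then $\kappa[\eta](t_1)\ge\frac12$.
\end{lemma}

\begin{proof}
Suppose not, and let $[t_1,t_2)$ be the maximal interval on which $\kappa=\kappa[\eta]<\frac12$. On this interval, \eqref{eq:G} shows that $\eta'$ is strictly increasing. By \eqref{eq:G} and \eqref{eq:kprime},
$$
(\tfrac12-\kappa)'\ge\eta'(\tfrac12-\kappa).
$$
So $(\frac12-\kappa)e^{-\eta}$ is nondecreasing, and this forces $t_2=\infty$. Then $\eta\to\infty$ and $\kappa\to-\infty$, which contradicts $0\le\eta'\le1$.
\end{proof}

\begin{lemma}\label{lem:limit}
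Suppose that $t_j\to\infty$ and $\ow(t_j)$ is bounded. Then a subsequence of $w(\cdot+t_j,\cdot)$ converges in $C^\infty_{\rm loc}(\R\times\Sp^{n-1})$ to a profile.
\end{lemma}

\begin{proof}
By \eqref{eq:osc}, \eqref{eq:G} and Lemma \ref{lem:extremal}, a subsequence converges locally uniformly to a semiconvex function $\xi(t)$ with $|\xi'|\le1$. The limit is a viscosity solution, so $\xi''=G(\xi,\xi')$ a.e.

Apply Lemma \ref{lem:modica} to $\xi(t)$ and to $\xi(-t)$. It gives $\xi'^2\le1-e^{-2\xi}$ at every point of differentiability. The same bound then holds for every subgradient of $\xi$. By \eqref{eq:G}, any $C^2$ function touching $\xi$ from below has second derivative at most $1$ at the contact point. Thus $\xi-t^2/2$ is concave, and $\xi\in C^{1,1}$.

Since $G$ is smooth near $\{\kappa\ge\frac12\}$, it follows that $\xi$ is a profile. Now apply Lemma \ref{lem:savin} in coordinate balls to $w(\cdot+t_j,\cdot)-\xi$. Together with Schauder estimates, this gives smooth convergence.
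\end{proof}

\section{Asymptotic behavior}\label{sec:asym}

Bubbles of the metric $g$ appear as valleys of $w$, and necks appear as peaks. When $\mu>1$, \eqref{eq:phi} provides $h_0>\xi_*$ and $c_0>0$ such that
$$
G(y,p)=\tfrac12(1-p^2)\big(1+\phi(\kappa)/\kappa\big)\le-c_0\qquad\text{for } y\ge h_0,\quad|p|\le\tfrac9{10}.
$$
Suppose $\uw\ge h_0$ on $[t_1,t_2]$ and $\uw'(t_1)<\frac9{10}$. Then \eqref{eq:subsuper} gives $\uw'(t)\le\max\{\frac9{10}-c_0(t-t_1),-\frac9{10}\}$ on $[t_1,t_2]$. With $L=2/c_0$, we conclude that
\begin{equation}\label{eq:turn}
\uw(t)<\uw(t_1)\qquad\text{for } t_1+L\le t\le t_2 .
\end{equation}

\subsection{Solutions that tend to infinity on the cylinder}

\begin{proposition}\label{prop:sandwich}
Suppose that $\mu\le1$, or that $\ow(t)\to\infty$. Then there is a profile $\xi$ with $\xi(t)\to\infty$ such that $\uw\le\xi\le\ow$ for all large $t$.
\end{proposition}

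\begin{proof}
{\bf Step 1.} We show that $\ow'$ and $\uw'$ have a positive lower bound for large $t$.

Let $\mu\le1$. Since $\ow$ is bounded below, $\ow'>-\frac12$ at some point. From there on $\ow'$ increases, because $G>0$ for $|p|\le1$. If $\ow'$ stayed nonpositive, then $\ow$ would be bounded and $\ow''$ would have a positive lower bound, which is impossible. So $\ow'\ge\delta$ for large $t$, with some $\delta\in(0,1]$.

Suppose $\uw'(t_1)\le\delta/4$ for some large $t_1$. By \eqref{eq:G}, $\uw''\le1$ wherever $\uw$ is large and $0\le\uw'\le\frac12$. Hence $\uw'\le\delta/2$ on $[t_1,t_1+\delta/4]$. At the right endpoint this gives $\ow-\uw\ge\delta^2/8$, contrary to \eqref{eq:osc}.

Now let $\mu>1$ and $\ow\to\infty$. By \eqref{eq:turn}, $\uw'\ge\frac9{10}$ for large $t$. Suppose $\ow'(t_1)\le\frac14$ for some large $t_1$. Since $\ow''\ge-n$, we get $\ow'\le\frac12$ on $[t_1-\frac1{4n},t_1]$. At the left endpoint this gives $\ow-\uw\ge\frac1{10n}$, again contrary to \eqref{eq:osc}.

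{\bf Step 2.} For large $y$, let $\overline t(y)$ and $\underline t(y)$ be the inverse functions of $\ow$ and $\uw$. By Step 1 and \eqref{eq:osc},
\begin{equation}\label{eq:D}
0\le\underline t(y)-\overline t(y)\to0\qquad\text{as } y\to\infty .
\end{equation}
Set $\ok(y)=\kappa[\ow](\overline t(y))$ and $\uk(y)=\kappa[\uw](\underline t(y))$. Then
\begin{equation}\label{eq:inverse}
\overline t\,'=(1-2e^{-2y}\ok)^{-1/2},\qquad\underline t'=(1-2e^{-2y}\uk)^{-1/2}.
\end{equation}
Lemma \ref{lem:modica} gives $\ok\ge\frac12$. The function $\ok$ jumps only downward, and $\uk$ only upward. By \eqref{eq:kprime} and \eqref{eq:subsuper},
$$
\frac{d\ok}{dy}\le\ok-\phi(\ok),\qquad\frac{d\uk}{dy}\ge\uk-\phi(\uk)\quad\text{where }\uk>\tfrac12 .
$$
By Gronwall's inequality, once $\ok$ equals $\frac12$ it stays there. Hence the functions
$$
\overline I(y)=\Theta(\ok(y))-y\qquad\text{and}\qquad\underline I(y)=\Theta(\uk(y))-y,
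$$
which take values in $[-\infty,\infty)$, are nonincreasing and nondecreasing, respectively.

If $\underline I>\overline I$ at some level, then $\uk>\ok$ at all higher levels. By \eqref{eq:inverse}, $\underline t-\overline t$ is then strictly increasing, which contradicts \eqref{eq:D}. Therefore $I_\infty=\lim\overline I\in[-\infty,\infty)$ satisfies $\underline I\le I_\infty\le\overline I$. That is,
$$
\uk(y)\le\Psi(y+I_\infty)\le\ok(y).
$$

{\bf Step 3.} Let $\tau(y)$ be a primitive of $\big(1-2e^{-2y}\Psi(y+I_\infty)\big)^{-1/2}$. It is well defined for large $y$, by the last inequality and \eqref{eq:inverse}. The function $\overline t-\tau$ is nondecreasing, the function $\underline t-\tau$ is nonincreasing, and the first lies below the second. So a constant lies between them. Adding this constant to $\tau$, we obtain $\overline t\le\tau\le\underline t$.

The inverse function $\xi$ of $\tau$ satisfies $\kappa[\xi]=\Psi(\xi+I_\infty)$ and $\xi'>0$. By \eqref{eq:kprime} it solves \eqref{eq:ode}, so it extends to a profile. It has the required properties.
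\end{proof}

\subsection{Reflection and the size of the necks}

For $0\le a<b$, put $m=(a+b)/2$. We say that the pair $(a,b)$ is \emph{ordered} if
$$
w(t,\theta)>w(2m-t,\theta)\ \text{ on }(m,b]\times\Sp^{n-1}\qquad\text{and}\qquad w_t(m,\cdot)>0 .
$$

\begin{lemma}\label{lem:reflect}
Let $(a(s),b(s))$, $s\in[0,1]$, be a continuous path with $0\le a(s)<b(s)$. Suppose that $w(b(s),\cdot)>w(a(s),\cdot)$ on $\Sp^{n-1}$ for every $s$. If the initial pair is ordered, then so is every pair on the path.
\end{lemma}

\begin{proof}
Let $r=(b-a)/2$. The quotient
$$
\frac{w(m+\sigma r,\theta)-w(m-\sigma r,\theta)}{\sigma}
$$
extends continuously to $\sigma=0$, jointly in all variables. The pair $(a,b)$ is ordered exactly when this quotient is positive on $[0,1]\times\Sp^{n-1}$. So being ordered is an open condition.

At a limit of ordered pairs on the path, the function $z=w(t,\theta)-w(2m-t,\theta)$ is nonnegative on $[m,b]\times\Sp^{n-1}$. It vanishes at $t=m$ and is positive at $t=b$. Equation \eqref{eq:w} is invariant under $t\mapsto2m-t$, so $z$ solves a linear uniformly elliptic equation with bounded coefficients. The strong maximum principle and Hopf's lemma show that the limit pair is ordered.
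\end{proof}

\begin{proposition}\label{prop:bounded}
If $\mu>1$ and $\liminf_{t\to\infty}\ow<\infty$, then $w$ is bounded.
\end{proposition}

\begin{proof}
Suppose not. Then $R(t):=\max_{[0,t]}\ow$ tends to infinity. Lemmas \ref{lem:limit} and \ref{lem:profile} give $\liminf\ow\le\xi_*<h_0$. Thus the components of $\{\uw>h_0\}$ are bounded intervals.

{\bf Claim.} If $(s,s')$ is such a component and $s$ is large enough, then $\max_{[s,s']}\uw\le R(s)$.

The claim leads to a contradiction as follows. Together with \eqref{eq:osc} it gives $R(s')\le R(s)+Ce^{-s}$. For large $t$, the function $R$ can increase only inside components on which $\ow$ exceeds $h_0+2$. Since $\ow'\le1$, these components have length at least $1$. So the sum of $e^{-s}$ over them is finite, and $R$ is bounded.

It remains to prove the claim. If it fails, there are components $(s_j,s_j')$ with $s_j\to\infty$ on which $\uw$ attains a value $h_j\in(R(s_j),R(s_j)+1)$. Let $b_j$ be the first point of $(s_j,s_j')$ at which $\uw=h_j$. Since $h_j\to\infty$ and $\ow'\le1$, we have $b_j-s_j\to\infty$.

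{\bf Step 1: a bubble precedes the component.} Pass to a subsequence such that $w(\cdot+s_j,\cdot)$ converges smoothly to a profile $\xi$. Then $\xi(0)=h_0$ and $\xi\ge h_0>\xi_*$ on $[0,\infty)$. By Lemma \ref{lem:profile}, $\xi$ is not periodic. So $\xi=\ln\cosh(t+\ell)$ for some $\ell>0$.

Put $t_j=s_j-\ell$ and $a_j=s_j-\ell/2$. For large $j$,
\begin{equation}\label{eq:start}
w_t>0\ \text{ on }[a_j,s_j]\times\Sp^{n-1},\qquad w(a_j,\cdot)<h_0,\qquad w_t(t_j-1,\cdot)<0 .
\end{equation}
In particular, $(a_j,s_j)$ is ordered.

{\bf Step 2: reflection.} Keep $a=a_j$, and move $b$ from $s_j$ to $b_j$. Along the way
$$
w(b,\cdot)\ge h_0>w(a_j,\cdot).
$$
Next keep $b=b_j$, and move $a$ from $a_j$ down to $0$. Along the way
$$
w(b_j,\cdot)\ge h_j>R(s_j)\ge w(a,\cdot).
$$
By Lemma \ref{lem:reflect}, all these pairs are ordered. Hence $w_t(m,\cdot)>0$ for every $m\in[b_j/2,(a_j+b_j)/2]$. The right endpoint of this interval exceeds $t_j$. So the last inequality in \eqref{eq:start} forces $b_j/2>t_j-1$. That is,
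\begin{equation}\label{eq:long}
b_j-s_j\ge s_j-C .
\end{equation}

{\bf Step 3: comparison of heights.} On $[s_j,b_j]$ we have $\uw\ge h_0$, and the maximum of $\uw$ is attained at $b_j$. By \eqref{eq:turn}, $\uw'\ge\frac9{10}$ on $[s_j,b_j-L]$. With \eqref{eq:long}, this gives
$$
h_j\ge\tfrac9{10}s_j-C .
$$
On the other hand, $\ow(0)$ and $\ow(s_j)$ are bounded. The slope bounds of Lemma \ref{lem:extremal} then give $\ow(t)\le\min\{t,s_j-t\}+C$ on $[0,s_j]$. Hence
$$
h_j\le R(s_j)+1\le\tfrac12s_j+C .
$$
The two bounds are incompatible for large $j$. This proves the claim.
\end{proof}

\subsection{Convergence to a radial solution}

The next argument is the usual averaging of the equation, as in \cite{CGS,HLT}.

\begin{proposition}\label{prop:conv}
If $\mu>1$ and $w$ is bounded, then there is a Fowler solution $\xi$ such that $|\nabla^i(w-\xi)|\le C_ie^{-t}$ for all $i\ge0$ and $t\ge1$.
\end{proposition}

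\begin{proof}
By Lemma \ref{lem:limit}, all derivatives of $w$ are bounded. Every limit profile is bounded, so it is not a bubble. Let $\eta(t)$ be the mean of $w(t,\cdot)$. Then, for large $t$, the point $(\eta,\eta')$ stays in a compact subset of $\{\kappa>\frac12\}$.

For $O\in O(n)$, the function $w(t,O\theta)-w(t,\theta)$ solves a linear uniformly elliptic equation whose coefficients have bounded derivatives. By \eqref{eq:osc} and Schauder estimates, all its derivatives are $O(e^{-t})$, uniformly in $O$. Averaging over $O$ gives $|\nabla^i(w-\eta)|\le C_ie^{-t}$.

Expand $F(e^{2w}A[w])=0$ about $\eta$, and average over the sphere. The linear term is a combination of $\partial_t^2$, $\partial_t$, $\Delta_\theta$ and $1$ applied to $w-\eta$, with coefficients that depend only on $t$. Its mean is zero. Hence $F(e^{2\eta}A[\eta])=O(e^{-2t})$, that is,
$$
\eta''=G(\eta,\eta')+O(e^{-2t}).
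$$
It follows that $I(\eta,\eta')=I_\infty+O(e^{-2t})$ for some $I_\infty\in\R$.

If $I_\infty=I(\xi_*,0)$, the nondegeneracy of this maximum gives $\eta-\xi_*=O(e^{-t})$. Otherwise $\{I=I_\infty\}$ is a periodic orbit. Near it there are smooth coordinates $(I,\vartheta)$ in which \eqref{eq:ode} reads $I'=0$, $\vartheta'=\Omega(I)$. Along $(\eta,\eta')$ we have $\vartheta'=\Omega(I_\infty)+O(e^{-2t})$. So $\eta=\xi+O(e^{-2t})$ for a periodic profile $\xi$.

In both cases $w-\xi=O(e^{-t})$ for a Fowler solution $\xi$. Schauder estimates give the bounds on the derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:complete}]
Propositions \ref{prop:sandwich}, \ref{prop:bounded} and \ref{prop:conv} cover all cases. Together with \eqref{eq:osc}, they give a profile $\xi$ with $w=\xi+O(e^{-t})$. This is \eqref{eq:asym}.

Statements (ii) and (iii), and the dichotomy in (i), follow from Lemma \ref{lem:profile}. If $\xi$ is periodic, then $e^{-2w}g_0$ is complete as $t\to\infty$. Otherwise $\xi'$ has a positive limit, and the rays to the origin have finite length. This proves the corollary.

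It remains to treat removability. Let $\mu>1$ and let $u_0$ be a bubble. Then $u$ extends continuously, with $u(0)=u_0(0)>0$. By Proposition \ref{prop:sandwich},
\begin{equation}\label{eq:cone}
\min_{|x|=r}u\le u(0)+Cr^2\qquad\text{and}\qquad\max_{|x|=r}u\ge u(0)-Cr^2 .
\end{equation}
The same holds for the transform of $u$ by any M\"obius map fixing $0$, since that transform is again a bounded solution in a punctured ball.

We now tilt test functions, as in \cite{CLN}. Let $\psi\in C^2$ touch $u$ from above at $0$. We must show that $F(A^\psi(0))\le0$. After a special conformal transformation, we may assume $\nabla\psi(0)=0$. After adding $|x|^4$, we may assume that the contact is strict on a small closed ball.

As $q\to0$ in $\R^n$, the maximum points of $u-\psi-q\cdot x$ on this ball tend to $0$. If they can be chosen different from $0$ along some sequence $q\to0$, then the equation at these points gives $F(A^\psi(0))\le0$ in the limit. If not, then $u\le\psi+q\cdot x$ for all small $q$. In that case $u\le u(0)-\varepsilon|x|+C|x|^2$ for some $\varepsilon>0$, which contradicts \eqref{eq:cone}. Test functions that touch from below are treated in the same way.
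\end{proof}

\section{Fowler ends}\label{sec:fowler}

Fix a Fowler solution $\xi$. After a translation, we may assume that it is even. Let $T$ be its period. If $\xi$ is constant, we take $T=1$ and read ``periodic'' as ``constant''. In this section, $O(e^{-\gamma t})$ includes all derivatives. The equation $\cM(\xi+\varphi)=0$ is equivalent to
\begin{equation}\label{eq:Q}
\cL\varphi=\cQ(\varphi),\qquad\cQ(\varphi):=\cL\varphi-(e^{2\xi}f_1)^{-1}\cM(\xi+\varphi).
\end{equation}
Here $\cQ$ is a smooth function of the $2$-jet of $\varphi$, defined near the zero jet. It is periodic in $t$, vanishes to second order at $\varphi=0$, and commutes with $O(n)$.

\subsection{Asymptotic expansion}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
By Proposition \ref{prop:conv}, $\varphi=w-\xi=O(e^{-t})$. Hence $\cL\varphi=O(e^{-2t})$. For $1<\gamma<\min\{2,\rho_2\}$, Lemma \ref{lem:linear}(ii) gives $y\in\R^n$ with
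$$
\varphi=-e^{-t}(1+\xi')\,y\cdot\theta+O(e^{-\gamma t}).
$$
The vector $y$ does not depend on $\gamma$. In view of \eqref{eq:xiy}, this proves (i).

Let $\cE$ be the space of finite sums of terms $t^je^{-\nu t}p(t)Y(\theta)$. Here $j\ge0$, $\nu\in\mathcal I[\xi]$, $p$ is smooth and periodic, and $Y$ is a spherical harmonic. Every element of $\cE$ is $O(e^{-t/2})$.

Each Taylor term of $\cQ$ is a multilinear differential operator with periodic coefficients that commutes with $O(n)$. The finite sums of spherical harmonics are exactly the smooth functions whose $O(n)$-orbits span a finite-dimensional space. Also, $\mathcal I[\xi]$ is closed under addition. Therefore each Taylor term maps $\cE$ into $\cE$.

Suppose that $\varphi=\psi+O(e^{-\gamma t})$ with $\psi\in\cE$ and $\gamma\ge1$. This holds for $\psi=0$ and $\gamma=1$. Expanding $\cQ$ to a high enough order, we find $\chi\in\cE$ with
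$$
\cQ(\varphi)=\cQ(\psi)+O(e^{-(\gamma+1/2)t})=\chi+O(e^{-(\gamma+1/2)t}).
$$
By Lemma \ref{lem:formal}, there is $\psi_1\in\cE$ with $\cL\psi_1=\chi$. Choose $\gamma'\in(\gamma+\frac14,\gamma+\frac12)$ different from all $\rho_l$. Lemma \ref{lem:linear}(ii), applied to $\varphi-\psi_1$, gives
$$
\varphi=\psi_1+\sum_{\rho_l<\gamma'}e^{-\rho_lt}p_lY_l+O(e^{-\gamma't}).
$$
So the assumption holds with $\gamma'$ in place of $\gamma$, and by induction it holds for arbitrarily large $\gamma$. Terms with $\nu>\gamma$ can be absorbed in the error. This proves (ii).
\end{proof}

\subsection{Existence}

Fix $\alpha\in(0,1)$. For $t_0\in T\mathbb N$, let $C^{k,\alpha}_\gamma$ be the space of functions on $[t_0,\infty)\times\Sp^{n-1}$ with finite norm
$$
\|\psi\|_{k}=\sup_{t\ge t_0}e^{\gamma t}\|\psi\|_{C^{k,\alpha}([t,t+1]\times\Sp^{n-1})} .
$$

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Put $\widehat\varphi=\widehat w-\xi$, and let $\cL^{-1}$ be the right inverse from Lemma \ref{lem:linear}(i). By \eqref{eq:Q}, the function $\widehat w+\psi$ solves \eqref{eq:w} if $\psi$ is a fixed point of
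$$
\mathcal T\psi=\cL^{-1}\Big[-(e^{2\xi}f_1)^{-1}\cM(\widehat w)+\cQ(\widehat\varphi+\psi)-\cQ(\widehat\varphi)\Big].
$$
We have $\|\mathcal T0\|_2\le C_1$, with $C_1$ independent of $t_0$. On the ball $\|\psi\|_2\le2C_1$, the local $C^{2,\alpha}$ norms of $\widehat\varphi+\psi$ are at most $Ce^{-t_0}$. Since $\cQ$ vanishes to second order,
$$
\|\mathcal T\psi-\mathcal T\widetilde\psi\|_2\le Ce^{-t_0}\|\psi-\widetilde\psi\|_2
$$
on this ball. For large $t_0$, the map $\mathcal T$ is therefore a contraction of the ball into itself. Its fixed point gives the solution, and Schauder estimates bound the higher derivatives of $\psi$.
\end{proof}

\appendix
\section{Appendix: properties of $\cL$}\label{app}

We keep the conventions of Section \ref{sec:fowler}. Formula \eqref{eq:L} follows from Euler's identity and the fact that the linearization of $A$ at $\xi$ is
$$
\nabla^2\varphi+d\varphi\otimes d\xi+d\xi\otimes d\varphi-\xi'\varphi_t\,g_0 .
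$$
The coefficients $\omega$ and $c$ are positive, even and periodic. The coefficient $d$ is odd and periodic, so its mean is zero. Hence the Wronskian of any two solutions of $\cL_lh=0$ is periodic.

\begin{lemma}\label{lem:floquet}
\begin{enumerate}[label=\rm(\roman*)]
\item If $\xi$ is constant, then ${\rm Ker}\,\cL_0$ is spanned by $\cos(\sqrt c\,t)$ and $\sin(\sqrt c\,t)$. Otherwise it is spanned by $\xi'$ and $p_0+c_1t\xi'$, with $p_0$ periodic and $c_1\in\R$.
\item For $l\ge1$, ${\rm Ker}\,\cL_l$ is spanned by $e^{-\rho_lt}p_l(t)$ and $e^{\rho_lt}p_l(-t)$, with $p_l$ positive and periodic. Moreover, $p_1=1+\xi'$ and $1=\rho_1<\rho_2<\cdots\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The constant case is immediate. Otherwise $\xi'$ is a nonzero periodic solution, and the monodromy matrix has determinant $1$. So this matrix is unipotent.

(ii) Differentiating \eqref{eq:xiy} in $y$ shows that $\cL_1\big(e^{-t}(1+\xi')\big)=0$. Also, $1+\xi'>0$. Now let $l\ge2$, and suppose that $\psi=e^{-\rho_{l-1}t}p_{l-1}>0$ lies in ${\rm Ker}\,\cL_{l-1}$. Conjugation by $\psi$ gives
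$$
\psi^{-1}\cL_l(\psi h)=h''+\Big(d+\frac{2\psi'}{\psi}\Big)h'-\omega(\lambda_l-\lambda_{l-1})h .
$$
This operator has periodic coefficients and a strictly negative zeroth-order term. By the maximum principle, it annihilates exactly one bounded function $h$ on $[0,\infty)$ with $h(0)=1$, and $0<h<1$ for $t>0$. Uniqueness gives $h(t+T)=h(T)h(t)$. Hence $\psi h=e^{-\rho_lt}p_l$, where $p_l$ is positive and periodic and
$$
\rho_l=\rho_{l-1}-T^{-1}\ln h(T)>\rho_{l-1}.
$$
If $\xi$ is constant, then $h$ is an exponential and $p_l$ is constant.

The second solution comes from the symmetry $t\mapsto-t$. Finally, as in \cite[Appendix A]{DY}, we evaluate the equation at a maximum point of $p_l$. There it gives $\rho_l^2-d\rho_l+c\ge\omega\lambda_l$. So $\rho_l\to\infty$.
\end{proof}

\begin{lemma}\label{lem:formal}
For every $\chi\in\cE$ there is $\psi\in\cE$ with $\cL\psi=\chi$.
\end{lemma}

\begin{proof}
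It suffices to solve $\cL_lh=t^je^{-\nu t}p(t)$. If $\xi$ is constant, this equation has constant coefficients and the result is elementary. Otherwise, use variation of constants with the basis of Lemma \ref{lem:floquet}. The Wronskian is periodic. For $\sigma\in\R$ and periodic $\widetilde p$, the function $t^ie^{\sigma t}\widetilde p(t)$ has a primitive of the form $e^{\sigma t}\sum_{k\le i+1}t^k\widetilde p_k(t)$ with periodic $\widetilde p_k$. This gives a solution of the required form.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\gamma>0$ differ from all $\rho_l$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\cL:C^{2,\alpha}_\gamma\to C^{0,\alpha}_\gamma$ has a bounded linear right inverse, whose norm does not depend on $t_0\in T\mathbb N$.
\item Suppose that $\varphi$ is smooth, $\varphi\to0$ uniformly as $t\to\infty$, and $\cL\varphi=O(e^{-\gamma t})$. Then there are spherical harmonics $Y_l$ of degree $l$ such that
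$$
\varphi=\sum_{\rho_l<\gamma}e^{-\rho_lt}p_l(t)Y_l(\theta)+O(e^{-\gamma t}).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By periodicity we may take $t_0=0$. Choose $N$ such that $\rho_N>\gamma$ and
$$
\omega\lambda_N\ge\gamma^2+\gamma|d|+c+1 .
$$
Suppose that $\cL\varphi=\chi$, where $\varphi(t,\cdot)$ is orthogonal to all harmonics of degree less than $N$. Wherever $h(t)=\|\varphi(t,\cdot)\|_{L^2}$ is positive,
$$
\cL_Nh\ge-\|\chi(t,\cdot)\|_{L^2}.
$$
The operator $\cL_N$ has a negative zeroth-order term, and $\cL_Ne^{-\gamma t}\le-e^{-\gamma t}$. Assume that $\varphi$ tends to $0$ at infinity, or that it vanishes at the right end of a finite interval. Then the maximum principle gives
\begin{equation}\label{eq:barrier}
h(t)\le\Big(h(0)+\sup_se^{\gamma s}\|\chi(s,\cdot)\|_{L^2}\Big)e^{-\gamma t}.
\end{equation}

(i) Split $\chi$ into its components of degree less than $N$ and the remainder. For the remainder, solve the Dirichlet problem with zero boundary values on $[0,S]\times\Sp^{n-1}$, among functions orthogonal to the harmonics of degree less than $N$. This is possible by \eqref{eq:barrier} and the Fredholm alternative. By \eqref{eq:barrier} and Schauder estimates, the solutions converge as $S\to\infty$ to a solution whose $C^{2,\alpha}_\gamma$ norm is at most $C\|\chi\|_0$.

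For the finitely many other components, use variation of constants. Integrate from $0$ in the coefficient of $e^{-\rho_lt}p_l$ when $\rho_l>\gamma$, and from $\infty$ in all other cases. For $l=0$ the kernel is bounded by $C(1+|t-s|)$. Each of the resulting solutions has $C^{2,\alpha}_\gamma$ norm at most $C\|\chi\|_0$.

(ii) The function $\varphi-\cL^{-1}\cL\varphi$ lies in ${\rm Ker}\,\cL$ and tends to zero. By Lemma \ref{lem:floquet}, its component of degree $0$ vanishes, and its component of degree $l$ is $e^{-\rho_lt}p_lY_l$ for $1\le l<N$. The rest has $L^2(\Sp^{n-1})$ norm at most $Ce^{-\gamma t}$, by \eqref{eq:barrier}. Interior estimates give the pointwise bounds for all derivatives.
\end{proof}

\begin{thebibliography}{99}\addcontentsline{toc}{section}{References}

\bibitem{CGS} L. A. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth. {\it Comm. Pure Appl. Math.} {\bf 42} (1989), 271--297.

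\bibitem{CLN} L. A. Caffarelli, Y.Y. Li and L. Nirenberg, Some remarks on singular solutions of nonlinear elliptic equations III: viscosity solutions including parabolic operators. {\it Comm. Pure Appl. Math.} {\bf 66} (2013), 109--143.

\bibitem{CHY} S.-Y. A. Chang, Z.-C. Han and P. Yang, Classification of singular radial solutions to the $\sigma_k$ Yamabe equation on annular domains. {\it J. Differential Equations} {\bf 216} (2005), 482--501.

\bibitem{CL97} C.-C. Chen and C.-S. Lin, Estimates of the conformal scalar curvature equation via the method of moving planes. {\it Comm. Pure Appl. Math.} {\bf 50} (1997), 971--1017.

\bibitem{DY} X. Du and H. Yang, Asymptotic expansions for conformal scalar curvature equations near isolated singularities. arXiv:2402.16597.

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, Symmetry and related properties via the maximum principle. {\it Comm. Math. Phys.} {\bf 68} (1979), 209--243.

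\bibitem{GV} M. Gursky and J. Viaclovsky, Convexity and singularities of curvature equations in conformal geometry. {\it Int. Math. Res. Not.} (2006), Art. ID 96890.

\bibitem{HHW} Q. Han, J.-Y. Hung and N. Wu, A parametrization of solutions to the Yamabe equation with isolated singularity. arXiv:2610.19984.

\bibitem{HLL} Q. Han, X. Li and Y. Li, Asymptotic expansions of solutions of the Yamabe equation and the $\sigma_k$-Yamabe equation near isolated singular points. {\it Comm. Pure Appl. Math.} {\bf 74} (2021), 1915--1970.

\bibitem{HL} Q. Han and Y. Li, Singular solutions to the Yamabe equation with prescribed asymptotics. {\it J. Differential Equations} {\bf 274} (2021), 127--150.

\bibitem{HJ1} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong and L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions I. arXiv:2609.28323.

\bibitem{HJ2} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong and L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions II. arXiv:2610.24703.

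\bibitem{HLT} Z.-C. Han, Y.Y. Li and E. V. Teixeira, Asymptotic behavior of solutions to the $\sigma_k$-Yamabe equation near isolated singularities. {\it Invent. Math.} {\bf 182} (2010), 635--684.

\bibitem{JLX} T. Jin, Y. Liao and J. Xiong, Classification and asymptotics for the boundary Yamabe equation with an isolated singularity. arXiv:2611.07636.

\bibitem{Ko} T. K\"onig, Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation. arXiv:2612.02331.

\bibitem{KMPS} N. Korevaar, R. Mazzeo, F. Pacard and R. Schoen, Refined asymptotics for constant scalar curvature metrics with isolated singularities. {\it Invent. Math.} {\bf 135} (1999), 233--272.

\bibitem{LL03} A. Li and Y.Y. Li, On some conformally invariant fully nonlinear equations. {\it Comm. Pure Appl. Math.} {\bf 56} (2003), 1416--1464.

\bibitem{Li06} Y.Y. Li, Conformally invariant fully nonlinear elliptic equations and isolated singularities. {\it J. Funct. Anal.} {\bf 233} (2006), 380--425.

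\bibitem{LN} Y.Y. Li and L. Nguyen, Harnack inequalities and B\^ocher-type theorems for conformally invariant, fully nonlinear degenerate elliptic equations. {\it Comm. Pure Appl. Math.} {\bf 67} (2014), 1843--1876.

\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations. {\it Comm. Partial Differential Equations} {\bf 32} (2007), 557--578.

\bibitem{V} J. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations. {\it Duke Math. J.} {\bf 101} (2000), 283--316.

\end{thebibliography}
\end{document}
```

Correction to the source above: in Theorem 1.5 (label `thm:exist`), the hypothesis on $\widehat w$ should read `$\cM(\widehat w)=O(e^{-\gamma t})$`, and the phrase "with `$\g'=\gamma$`" should be deleted.
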